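\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{Lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\ic}{{\rm i}}
\newcommand{\dd}{{\rm d}}
\newcommand{\Op}{{\rm Op}}
\newcommand{\Hf}{H_{\rm f}}
\newcommand{\Pf}{P_{\rm f}}
\newcommand{\Hs}{H_{\rm s}}
\newcommand{\Ps}{P_{\rm s}}
\newcommand{\As}{A_{\rm s}}
\newcommand{\Es}{E_{\rm s}}
\newcommand{\Aex}{A_{\rm ex}}
\newcommand{\Frad}{F_{\rm rad}}
\renewcommand{\Re}{{\rm Re}\,}
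\renewcommand{\Im}{{\rm Im}\,}

\begin{document}
\title{Lorentz force and radiation reaction for the massless Pauli-Fierz model
in slowly varying external fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a spinless electron coupled to the quantized Maxwell field, with neither
photon mass nor infrared cutoff, in external potentials varying on the scale
$\eps^{-1}$. We prove that for times of order $\eps^{-1}$ the dressed electron moves
classically with its renormalized kinetic energy, and that the correction of order
$\eps$ is given by the \emph{Abraham-Lorentz-Dirac force} in Landau-Lifshitz form.
This holds for every value of the charge if the momentum stays small, and up to any
momentum smaller than $mc$ if the charge is small.
\end{abstract}

\section{Introduction}

An accelerated charge radiates and is slowed down by its own radiation. A quantum
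model of an electron coupled to the Maxwell field should predict both the Lorentz force
and this friction, when the external fields vary slowly.

For the classical Abraham model this was proved by Kunze and Spohn \cite{ks}. On the
quantum side, Teufel and Spohn \cite{ts} derived the leading, Hamiltonian, motion of a
dressed electron when the bosons are massive, so that the ground state band is isolated.
A mass, however, suppresses the radiation. For massless photons there is no gap, and an
electron with non-zero velocity has no ground state in Fock space \cite{fro,hh1}: it is
an \emph{infraparticle}. We refer to \cite[Chapters 15 and 16]{spohn} for the resulting
problem. In the massless case, Tenuta and Teufel \cite{tt} and Tenuta \cite{ten}
obtained effective Hamiltonians and Larmor's formula in a limit where the velocities
tend to zero. Bach, Chen, Faupin, Fr\"ohlich and Sigal \cite{bcffs} obtained the
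dynamics with the renormalized kinetic energy at weak coupling, for slowly varying data
and for times during which the momentum stays small. A different limit, in which the
whole field becomes classical, is studied in \cite{afh}. The Lorentz-Dirac force was
obtained from QED by Higuchi and Martin \cite{hig,hm}, formally and to lowest order in
the charge. To our knowledge, for massless photons at fixed charge and changes of
velocity of order one, neither the Hamiltonian motion nor the radiation reaction has been
proved. In this paper we prove both.\\

We consider the spinless \emph{Pauli-Fierz model}, in Gaussian units with $\hbar=c=1$
and bare mass one:
\begin{equation}\label{lab}
\tfrac12\big(-\ic\nabla_x+eA(x)-\Aex(\eps x)\big)^2+V(\eps x)+\Hf .
\end{equation}
Here $A$ is the quantized vector potential with a fixed ultraviolet cutoff, $e\in\R$,
and $\Aex,V$ are real, smooth and bounded with all their derivatives. We conjugate by
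$e^{\ic x\cdot\Pf}$, which does not affect the position, and set $q=\eps x$. Then
(\ref{lab}) becomes the operator
\[
H^\eps=H\big(-\ic\eps\nabla_q-\Aex(q)\big)+V(q),\qquad
H(P)=\tfrac12\big(P-\Pf+eA(0)\big)^2+\Hf ,
\]
on $L^2(\R^3_q)\otimes\F$. Precise definitions are given in Section \ref{sec def}.

Let $E(P)=\inf{\rm spec}\,H(P)$. In Proposition \ref{shell} we find a number
$p_*=p_*(e)\in(0,1]$, with $p_*\to1$ as $e\to0$, such that $E$ is smooth for $|P|<p_*$,
and such that $H(P)$ with a small infrared cutoff $\si$ has there a simple ground state
$\Psi_\si(P)$, which we take real, normalized and smooth in $P$.

The classical Hamiltonian is $h(q,p)=E(P)+V(q)$, where $P=p-\Aex(q)$. We denote by
$\Phi_\tau$ its flow and by $v=\nabla E(P)$ the velocity, and we set
$\gamma=(1-v^2)^{-1/2}$. The \emph{radiation reaction} is the function on phase space
\begin{equation}\label{frad}
\Frad=\frac{2e^2}{3}\Big(\gamma^2\ddot v+3\gamma^4(v\cdot\dot v)\dot v
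+\gamma^4(v\cdot\ddot v)v+3\gamma^6(v\cdot\dot v)^2v\Big),
\end{equation}
where the dots are derivatives along $\Phi_\tau$. Let $q^\eps_\tau(\xi)$ be the position
at time $\tau$ of the solution, with initial point $\xi=(q,p)$, of the
\emph{Landau-Lifshitz equation}
\begin{equation}\label{LL}
\dot q=\nabla E(P),\qquad
\dot P=-\nabla V(q)+\dot q\wedge{\rm curl}\,\Aex(q)+\eps\Frad .
\end{equation}

Let $\Op$ be the Weyl quantization with parameter $\eps$. We consider a compact set
$\cK\subset\R^6$, a time $\tau_0>0$ and unit vectors $\varphi=\varphi^\eps\in L^2(\R^3)$
such that:
\[
\left.\begin{array}{ll}
(i)&\Aex\textit{ and }V\textit{ vanish near }\{q\,|\,(q,p)\in\cK\},\\[1mm]
(ii)&\textit{for some }p_1<p_*,\ |P|<p_1\textit{ on }\Phi_\tau(\cK)
\textit{ for all }0\le\tau\le\tau_0,\\[1mm]
(iii)&\|\varphi-\Op(\chi)\varphi\|=O(\eps^\infty)\textit{ for all }
\chi\in C_0^\infty(\R^6)\textit{ equal to }1\textit{ near }\cK .
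\end{array}\right\}\quad(I)
\]
Thus the electron comes from a field-free region. Wave packets, WKB states and their
superpositions are allowed. We fix a real $\chi$ as in $(iii)$ whose support still
satisfies $(i)$ and $(ii)$, and set $\chi_\tau=\chi\circ\Phi_{-\tau}$. To define $h$
globally, we replace $E$ outside $\{|P|\le p_1\}$ so as to get a function in
$C_0^\infty(\R^3)$. The state of the system is
\[
\psi(\tau)=e^{-\ic\tau H^\eps/\eps}\psi(0),\qquad
\psi(0)=1_{\{|p|\le p_1\}}\Psi_\mu(p)\varphi,\quad p=-\ic\eps\nabla_q,
\]
where $\mu=\eps^m$ and $m\ge2$ is fixed and arbitrary. The cutoff $\mu$ only serves to
place the initial photon cloud in Fock space. The Hamiltonian has no infrared cutoff.

Our results are the following.

\begin{teo}\label{main state}
Assume (I) and let $\si=\eps^{4/5}$. Then, uniformly for $0\le\tau\le\tau_0$,
\[
\psi(\tau)=\Op\big(\chi_\tau\,\Psi_\si(P)\otimes\Xi_\tau\big)\,
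e^{-\ic\tau\Op(h)/\eps}\varphi+O(\eps^{1/6})
\]
in norm. Here $\Xi_\tau(\xi)$, defined in subsection \ref{sub soft}, is the coherent
state of the photons with $\mu\le|k|<\si$ which describes the classical field of the
trajectory arriving at $\xi$ at time $\tau$.
\end{teo}

\begin{teo}\label{main LL}
Assume (I). Let $\zeta:\R^3\to\R$ be smooth and bounded with all its derivatives. Then,
uniformly for $0\le\tau\le\tau_0$,
\[
\big(\psi(\tau),\zeta(q)\psi(\tau)\big)
=\big(\varphi,\Op(\chi\;\zeta\circ q^\eps_\tau)\varphi\big)+O(\eps^{7/6}).
\]
\end{teo}

In other words, the distribution of the position is obtained by transporting the Wigner
function of $\varphi$ with the dissipative equation (\ref{LL}), up to an error of
smaller order than the friction term. The ultraviolet cutoff enters (\ref{LL}) only
through $E$. We do not treat spin, and our lower bound on $p_*$ is not explicit.\\

The starting point of the proofs is the treatment of the Nelson model by Panati
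\cite{panati}, which builds on \cite{arai,g}. There the infrared singular part of the
coupling is a classical source. It is removed by a coherent shift, the remainder is
regular because the particles are localized, and the pullthrough formula gives the
compactness of the cutoff ground states. Here the singular part is the current of a
charge with velocity $v$, and the remainder is the coupling to the fluctuation of the
velocity. The electron is not localized, but this fluctuation is small between states of
low energy. Compactness gives a spectral gap at one small scale, for any charge. From
there, shifting one shell of photons at a time, we show that derivatives in $P$ cost less
than any power of the infrared cutoff. This allows an adiabatic treatment of the photons
with frequency well above $\eps$. For the others the shift has to depend on the whole past
trajectory, and the radiation reaction comes from the derivative of the resulting
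coherent state with respect to the momentum.

The construction shell by shell is due to Pizzo \cite{pizzo}. At weak coupling it gives
the ground states in the coherent representation and the $C^2$ regularity of $E$, see
\cite{cfp,fp}. We also need all the derivatives of the ground state and of the reduced
resolvent, so we give a complete proof. The expansion of subsection \ref{sub hard} is
that of space-adiabatic perturbation theory \cite{ns,pst}. Reading a shift of the position
from momentum derivatives of the emission amplitudes is the idea of \cite{hig,hm}.\\

Section \ref{sec def} contains the definitions. In Section \ref{sec reg} we introduce a
regularity condition and check it at one scale, and in Section \ref{sec unif} we carry it
to all smaller scales. Theorems \ref{main state} and \ref{main LL} are proved in Sections
\ref{sec state} and \ref{sec LL}. Two appendices contain some angular integrals and the
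standard tools that we use.

\section{Definitions and basic constructions}\label{sec def}

\subsection{Notation}

Scalar products $(\cdot,\cdot)$ are antilinear on the left, while $a\cdot b$ and $a^2$
are bilinear on $\C^3$. $B(P_0,r)$ is the open ball in $\C^3$.

\medskip\noindent\textbf{Definition.} We write $X=O(\si^{s-})$ if
$\|X\|\le C_\eta\si^{s-\eta}$ for every $\eta>0$ and small $\si$. An $\eps$-dependent
function on $\R^6$, with scalar, vector or operator values, belongs to $S^s$ if it is
$O(\eps^{s-})$ together with each of its derivatives, uniformly on $\R^6$ and in the time
parameter. On an open subset we ask for locally uniform bounds.\medskip

By \emph{interpolation} we mean the following consequence of the Landau-Kolmogorov
inequalities. If all derivatives of $X$ are $O(\si^{s'})$ for one fixed $s'$, and
$X=O(\si^{s-})$, locally uniformly on an open set, then all derivatives of $X$ are
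$O(\si^{s-})$, locally uniformly.

\subsection{Fock space and coherent states}

Let $\om=|k|$, $n=k/|k|$, and let $P_\perp$ be the projection onto $n^\perp$. We denote by
$\F$ the bosonic Fock space over $\mathfrak h=P_\perp L^2(\R^3;\C^3)$, by $\Omega$ its
vacuum and by $N$ the number operator, and we set $\Hf=\dd\Gamma(\om)$,
$\Pf=\dd\Gamma(k)$. The annihilation operator $a(k)$ has three components. For an
interval $I$, $\F_I$ is the Fock space of the photons with $|k|\in I$, and
$\F_\si=\F_{[\si,\infty)}$. These spaces are tensor factors of $\F$, and also subspaces
of $\F$ after tensoring with the vacuum. The word \emph{real} refers to complex
conjugation of wave functions in $k$.

For $g\in\mathfrak h$ let $W(g)=e^{a^*(g)-a(g)}$. If $0\le b\le1$ is a function of $k$,
one checks on exponential vectors that
\begin{equation}\label{normal}
W(g)\Gamma(b)W(g)^*=e^{-(g,(1-b)g)}\,e^{a^*((1-b)g)}\,\Gamma(b)\,e^{a((1-b)g)} .
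\end{equation}
We also use $\|(N+1)^jW(g)\psi\|\le C_j\|(N+1+\|g\|^2)^j\psi\|$ for $j\in\mathbb N$.

\subsection{The Pauli-Fierz model}

Let $\rho\in C_0^\infty(\R^3)$ be real and radial, with $\rho(0)=1$. We set
\[
G(k)=\frac{\rho(k)}{2\pi\,\om^{1/2}},\qquad
A(x)=\int G(k)\big(e^{\ic k\cdot x}a(k)+e^{-\ic k\cdot x}a^*(k)\big)\dd k .
\]
The following facts are known for every $e\in\R$. They also hold if $\rho$ is multiplied
by $1_{\{|k|\ge\si\}}$.
\begin{description}
\item[(F1)] The operator (\ref{lab}) is self-adjoint on $D(\Delta_x)\cap D(\Hf)$
\cite{hiro1,hh2}; the terms with $\Aex$ and $V$ are infinitesimal perturbations. The
operator $H(P)$ is self-adjoint on $\D=D(\Pf^2)\cap D(\Hf)$ \cite{hiro2,lms}.
\item[(F2)] $E(P)\ge E(0)$ for all $P$, and $\dim\ker(H(0)-E(0))\le1$ (see \cite{hiro2}
and \cite[Section 15.2]{spohn}).
\end{description}
We give $\D$ the graph norm of $\Pf^2+\Hf$. Note that $H(P)$ is real.

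\subsection{Infrared cutoff Hamiltonians}

For $0<\si\le1$ let $A_\si$ be the part of $A(0)$ with $|k|\ge\si$. On $\F_\si$ we define
\[
w_\si(P)=P-\Pf+eA_\si,\qquad H_\si(P)=\tfrac12w_\si(P)^2+\Hf,\qquad
E_\si(P)=\inf{\rm spec}\,H_\si(P).
\]
The same expression defines an element of $\mathcal B(\D,\F)$ which is norm continuous in
$(e,\si,P)$, up to $\si=0$. Hence its graph norm is equivalent to the norm of $\D$,
uniformly in $\si$ and for bounded $e,P$. For $P\in\C^3$, $H_\si(P)$ is an analytic family
of type (A), with real part $H_\si(\Re P)-\frac12|\Im P|^2$. In particular
\begin{equation}\label{wbound}
\|w_\si(P)\psi\|^2\le2\,\Re(\psi,H_\si(P)\psi)+2|\Im P|^2\|\psi\|^2 .
\end{equation}
The next lemma is a version of a known inequality, see \cite{lms}.

\begin{Lemma}\label{lip}
For $P,k\in\R^3$ one has $E_\si(P)\ge E_\si(0)$ and $E_\si(P-k)\ge E_\si(P)-|P||k|$.
If $|P|\le1$, then $E_\si(P)\to E(P)$ as $\si\to0$.
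\end{Lemma}

\begin{proof}
On the whole of $\F$ the cutoff operator is a direct integral of operators
$H_\si(P-k)+t$ with $|k|\le t$, where $k,t$ are the momentum and the energy of the
photons below $\si$. The bottom of its spectrum therefore lies between
$\inf_k(E_\si(P-k)+|k|)$ and $E_\si(P)$. By (F2),
$\inf E_\si\ge\inf_k(E_\si(k)+|k|)$. A minimizing sequence for the right side must tend
to $0$, and $E_\si$ is continuous, so $\inf E_\si=E_\si(0)$.

The function $E_\si$ is radial. Since $H_\si(P)-P^2/2$ is affine in $P$, the function
$F(s)=s^2/2-E_\si(s)+E_\si(0)$ is convex and even, and $0\le F(s)\le s^2/2$. Let $s=|P|$
and $s'=|P-k|$. If $s'\le s$, then $F(s')\le F(s)$. If $s<s'\le2s$, then
$F(s')-F(s)\le(s'-s)F(2s)/s\le2s(s'-s)$. If $s'>2s$, then
$E_\si(s')-E_\si(s)\ge-s^2/2$. In each case $E_\si(s')-E_\si(s)\ge-s|s'-s|$.

For $|P|\le1$ the bottom of the spectrum on $\F$ is thus $E_\si(P)$, and the last claim
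follows from norm resolvent convergence.
\end{proof}

\subsection{A shell of soft photons}\label{sub shell}

Let $0<\si'<\si\le1$. We denote by $\Hs,\Ps,\As$ the parts of $\Hf,\Pf,A(0)$ acting on
$\F_{[\si',\si)}$, and set $z=e\As-\Ps$. On $\F_{\si'}=\F_\si\otimes\F_{[\si',\si)}$,
\begin{align}
H_{\si'}(P)&=H_\si(P)+w_\si(P)\cdot z+\tfrac12z^2+\Hs\label{split1}\\
&=H_\si(P-\Ps)+\Hs+e\As\cdot w_\si(P-\Ps)+\tfrac12e^2\As^2 .\label{split2}
\end{align}
The usual bounds on field operators give
\begin{equation}\label{Abound}
\|\As\psi\|\le C\si^{1/2}\|(\Hs+\si)^{1/2}\psi\|,\qquad
\|\As^2\psi\|\le C\si\|(\Hs+\si)\psi\|,
\end{equation}
and, $N$ being the number of photons in the shell,
\begin{equation}\label{zbound}
\|(N+1)^jz\psi\|+\|(N+1)^j\Hs\psi\|\le C_j\si\|(N+1)^{j+1}\psi\| .
\end{equation}
For $v\in\C^3$ with $|v|\le\bar v<1$, let $\om_v=\om-v\cdot k$ and
\[
g_v=-1_{[\si',\si)}(\om)\frac{eG\,P_\perp v}{\om_v},\qquad
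\Es(v)=-\int\om_v\,g_v^2\,\dd k,\qquad K(v)=\Hs+v\cdot z-\Es(v).
\]
Then $|\Es(v)|\le C\si$ and $\|g_v\|^2\le C\ln(\si/\si')$. The function $g_v$ is the
Bloch-Nordsieck cloud \cite{bn}. For real $v$,
\begin{equation}\label{vanhove}
K(v)=W(g_v)\,\dd\Gamma(\om_v)\,W(g_v)^*,
\end{equation}
and by (\ref{Abound}) the operators $K(v)+\si$ and $\Hs+\si$ are bounded by each other,
uniformly in $\si,\si'$, both as operators and as forms.

\begin{Lemma}\label{semigroup}
For complex $v$ with $|v|\le\bar v$ and all $t\ge0$, one has
$\|e^{-tK(v)}\|\le(\si/\si')^C$.
\end{Lemma}

\begin{proof}
Let $t>0$, $b=e^{-t\om_v}$ and $f=(1-b)g_v$. By (\ref{normal}), (\ref{vanhove}) and
analytic continuation in $v$,
\[
e^{-tK(v)}=e^{-\int g_v\cdot f}\,e^{a^*(f)}\,\Gamma(b)\,e^{a(\bar f)}
\]
between exponential vectors. Formula (\ref{normal}) also shows that
$\|e^{a^*(f)}\Gamma(|b|^{1/2})\|^2=\exp(f,(1-|b|)^{-1}f)$. Since $|\om_v|\le C\,\Re\om_v$,
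we have $|1-b|\le C(1-|b|)$. Hence $\|e^{-tK(v)}\|\le\exp(C\|g_v\|^2)$.
\end{proof}

\section{Regularity condition}\label{sec reg}

We fix $p_0\in(0,1)$ and set $\delta=(1-p_0)/2$. The point $P_0$ is always real, with
$|P_0|\le p_0$. In Lemmas \ref{criterion} and \ref{step} the constants depend only on
$p_0$, on $\rho$ and on an upper bound for $|e|$, unless otherwise stated.

\medskip\noindent\textbf{Definition.} Let $0<\si,r\le1$. We say that $(P_0,\si,r)$
satisfies the \emph{regularity condition} $(R)$ if:
\begin{description}
\item[(R1)] $E_\si(P_0)$ is a simple eigenvalue of $H_\si(P_0)$, at distance at least
$\delta\si$ from the rest of the spectrum;
\item[(R2)] this eigenvalue and its projection extend analytically to $B(P_0,r)$, as an
eigenvalue $E_\si(P)$ and a rank one eigenprojection $\Pi(P)$ commuting with $H_\si(P)$.
Moreover, with $L(P)=H_\si(P)-E_\si(P)$,
\[
\|\Pi(P)\|\le2,\qquad
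\|(L(P)+\si\Pi(P)+\la)^{-1}\|\le\frac2{\la+\delta\si}\quad\hbox{for all }\la\ge0 .
\]
\end{description}

Under $(R)$, splitting with $\Pi$ and $1-\Pi$ gives
\begin{equation}\label{res}
\|(L(P)+\la)^{-1}\|\le8/\la\qquad\hbox{for }\la>0,\ P\in B(P_0,r).
\end{equation}
So at real points the extension is the bottom of the spectrum, and the notation is
consistent. From $\nabla E_\si={\rm tr}(w_\si\Pi)$ and (\ref{wbound}) we get
$|\nabla E_\si|\le C(1+|E_\si|)^{1/2}$. With Cauchy's estimate and Lemma \ref{lip} this
yields
\begin{equation}\label{hess}
|E_\si|+|\nabla E_\si|\le C\ \hbox{ on }B(P_0,r),\qquad
|\nabla^2E_\si|\le C/r\ \hbox{ on }B(P_0,r/2),\qquad|\nabla E_\si(P_0)|\le p_0 .
\end{equation}

To check $(R)$ it is enough to know an approximate eigenvalue.

\begin{Lemma}\label{criterion}
Assume (R1). Let $\cE$ be analytic on $B(P_0,r_1)$, $r_1\le1$, with $\cE(P_0)$ real and
$|\cE(P_0)-E_\si(P_0)|\le\si/2$. Suppose that
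\[
\|(H_\si(P)-\cE(P)+\la)^{-1}\|\le C_1/\la\qquad\hbox{for }\la\ge\si,\ P\in B(P_0,r_1).
\]
Then $(P_0,\si,cr_1)$ satisfies (R), where $c>0$ depends only on $C_1$ and $p_0$.
\end{Lemma}

\begin{proof}
For $\la\ge0$ let $T_\la(P)=(H_\si(P)-\cE(P)+\si+\la)^{-1}$, and let $s=|P-P_0|/r_1$. By
the Schwarz lemma, $\|T_\la(P)-T_\la(P_0)\|\le2C_1s/(\la+\si)$. The self-adjoint operator
$\si T_0(P_0)$ has a simple largest eigenvalue in $[2/3,2]$, at a distance from the rest
of the spectrum which is bounded below in terms of $\delta$. For $s\le c$ the Riesz
projection gives analytic $\Pi(P)$ and $E_\si(P)$. Moreover $\Pi$ and $(E_\si-\cE)/\si$
differ by $O(s)$ from their values at $P_0$.

Set $Y=\cE-E_\si+\si\Pi-\si$, so that $L+\si\Pi+\la=(1+YT_\la)T_\la^{-1}$. At $P_0$ the
inverse of the left side has norm at most $(\la+\delta\si)^{-1}$, and
$(1+YT_\la)^{-1}=1-Y(L+\si\Pi+\la)^{-1}$ is bounded uniformly in $\la$. Since $YT_\la$
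varies by $O(s)$, the operator $T_\la(1+YT_\la)^{-1}$ exists for small $s$ and varies by
$O(s/(\la+\si))$. This gives (R2).
\end{proof}

Next we prove a spectral gap at $P=0$, for any charge. We use the compactness argument of
\cite{g,panati}, applied to all states of low energy. The energy inequality is used in
the pullthrough formula in the spirit of \cite{hs}.

\begin{prop}\label{gap0}
Let $e\in\R$. For $\si$ small enough, the spectral subspace of $H_\si(0)-E_\si(0)$ for
$[0,\si/2]$ has dimension one.
\end{prop}

\begin{proof}
Write $L=H_\si(0)-E_\si(0)$ and $w=w_\si(0)$. Let $\si\to0$ along a sequence, and let
$\psi_\si$ be unit vectors whose spectral support for $L$ lies within $\si^2$ of some
$\la=\la_\si\in[0,\si/2]$. We claim that the sequence $(\psi_\si)$ is relatively compact
in $\F$.

For $|k|\ge\si$ let $M_k=H_\si(-k)-E_\si(0)-\la+\om$. By Lemma \ref{lip},
$M_k\ge\om/2$. The pullthrough formula reads
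\[
a(k)\psi_\si=M_k^{-1}a(k)(L-\la)\psi_\si-eG(k)M_k^{-1}P_\perp w\psi_\si .
\]
The square of the $L^2(\dd k)$ norm of the first term is at most
$4\si^{-3}\|\Hf^{1/2}(L-\la)\psi_\si\|^2=O(\si)$. Let $\nu\in\R^3$ be a unit vector
orthogonal to $k$. The inequality $H_\si(-k\pm\om^{1/2}\nu)\ge E_\si(0)$ gives
$\pm\om^{1/2}\nu\cdot w\le M_k$. Also $(\psi_\si,M_k\psi_\si)\le C\om$ on the support of
$\rho$. Hence
\[
\|M_k^{-1}\nu\cdot w\,\psi_\si\|\le\|M_k^{-1/2}\|\,\om^{-1/2}\,\|M_k^{1/2}\psi_\si\|
\le C\om^{-1/2}.
\]
So the second term is bounded by the square integrable function $C|\rho|/\om$. By the
resolvent identity it is also Lipschitz in $k$ on each compact subset of
$\R^3\setminus\{0\}$, uniformly for small $\si$.

It follows that $(\psi_\si,N\psi_\si)\le C$. It also follows that $a(\cdot)\psi_\si$ is
approximated in $L^2$, uniformly for small $\si$, by its averages over finitely many small
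cubes. Taking transverse parts of the corresponding step functions we obtain, for each
$\eta>0$, a finite rank projection $Q$ on $\mathfrak h$ with
$\limsup(\psi_\si,\dd\Gamma(1-Q)\psi_\si)\le\eta$. Now $1-\Gamma(Q)\le\dd\Gamma(1-Q)$,
and $\Gamma(Q)1_{\{N\le j\}}$ has finite rank for each $j$. This proves the claim.

The vectors $\psi_\si$ are bounded in $\D$, so $(H(0)-E(0))\psi_\si\to0$, and every limit
point is a ground state of $H(0)$. If the proposition were false, we could divide
$[0,\si/2]$ into intervals of length at most $\si^2$ and find two such sequences,
orthogonal to each other. This contradicts (F2).
\end{proof}

\begin{prop}\label{start}
Let $\kappa_*>0$.
\begin{enumerate}
\item[(i)] Let $e\in\R$ and $p_0=1/2$. There are $\si_0,r_0,p>0$ with
$\si_0\le\kappa_*r_0$ such that $(P_0,\si_0,r_0)$ satisfies (R) for all $|P_0|\le p$.
\item[(ii)] Let $p_0<1$. If $|e|$ is small enough, the same holds with $p=p_0$.
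\end{enumerate}
\end{prop}

\begin{proof}
$(i)$ We keep the notation $L,w$. For a real unit vector $\nu$, the inequality
$H_\si(\pm\sqrt{2\la}\,\nu)\ge E_\si(0)$ gives
$\|(L+\la)^{-1/2}\nu\cdot w(L+\la)^{-1/2}\|\le(2\la)^{-1/2}$. Since
$H_\si(P)=H_\si(0)+P\cdot w+P^2/2$, a Neumann series gives
\[
\|(H_\si(P)-E_\si(0)+\la)^{-1}\|\le2/\la\qquad\hbox{for }\la\ge\si,\
P\in B(0,\si^{1/2}/4).
\]
Let $c$ be the constant of Lemma \ref{criterion} for $C_1=2$. Choose $\si_0$ so small
that Proposition \ref{gap0} applies and $\si_0\le\kappa_*r_0$, where
$r_0=c\si_0^{1/2}/8$. As $\delta=1/4$, the hypotheses of Lemma \ref{criterion} hold by
continuity for $P_0$ near $0$, with $\cE=E_{\si_0}(0)$ and $r_1=\si_0^{1/2}/8$.

$(ii)$ Take $\cE(P)=P^2/2$, $r_1=1-p_0$, $r_0=cr_1$ and $\si_0=\min(\kappa_*,1)r_0$. For
$e=0$ the operator $H_{\si_0}(P)-\cE(P)=\frac12\Pf^2-P\cdot\Pf+\Hf$ is normal, with
non-negative real part on $B(P_0,r_1)$. At $P_0$ it has the simple eigenvalue $0$ and a
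gap at least $2\delta\si_0$. Its resolvent at $-\la$ is bounded in $\mathcal B(\F,\D)$,
uniformly for $\la\ge\si_0$, and the interaction is $O(e)$ in $\mathcal B(\D,\F)$. So
Lemma \ref{criterion} applies with $C_1=2$ for small $|e|$.
\end{proof}

\section{Estimates uniform in the infrared cutoff}\label{sec unif}

\subsection{Induction Lemma}

The next lemma lowers $\si$ by a power of $\si/r$, while $r$ only loses a logarithm.

\begin{Lemma}\label{step}
There are $\kappa_*,c,C>0$ with the following property. Let $(P_0,\si,r)$ satisfy (R)
with $\kappa:=\si/r\le\kappa_*$, and let $\si'=\theta\si$ with
$\kappa^{1/40}\le\theta\le1/2$. Then $(P_0,\si',cr/|\ln\kappa|)$ satisfies (R), and
\begin{equation}\label{roughE}
\big|E_{\si'}(P_0)-E_\si(P_0)-\Es(\nabla E_\si(P_0))\big|\le C\kappa^{1/8}\si .
\end{equation}
\end{Lemma}

\begin{proof}
We use subsection \ref{sub shell} with $v=\nabla E_\si(P)$, and write $v_0$ for the value
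at $P_0$. Note that $\si\le\kappa$. We take $P\in B(P_0,c_1r)$, with $c_1$ so small that
$|P|,|v|\le(1+p_0)/2$; this is possible by (\ref{hess}). Set
\[
\cE(P)=E_\si(P)+\Es(v),\qquad u=w_\si(P)-v,\qquad H^0(P)=L(P)+K(v).
\]
By (\ref{split1}),
\begin{equation}\label{diff}
H_{\si'}(P)-\cE(P)=H^0(P)+u\cdot z+\tfrac12z^2 .
\end{equation}

\emph{Step 1.} If $c_1$ is small and $\la_0=C_2\si$ with $C_2\ge1$ large, then
\begin{equation}\label{step1}
\|(H_{\si'}(P)-\cE(P)+\la)^{-1}\|\le C/\la\qquad\hbox{for }\la\ge\la_0 .
\end{equation}
We first show that, for real $k$ with $|k|\le t$ and $\la>0$,
\begin{equation}\label{fiber}
\|(H_\si(P-k)-E_\si(P)+t+\la)^{-1}\|\le C/(t+\la).
\end{equation}
Suppose $t\le c_0r$. By (\ref{hess}), the number $E_\si(P-k)-E_\si(P)+t+\la$ differs by
at most $C(c_0+c_1)t$ from $t+\la-v_0\cdot k\ge(1-p_0)(t+\la)$. For small $c_0,c_1$,
(\ref{fiber}) follows from (\ref{res}) at the point $P-k$. Suppose $t\ge c_0r$. At
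$P=P_0$, (\ref{fiber}) follows from Lemma \ref{lip}. Passing from $P_0$ to $P$ adds
$(P-P_0)\cdot w_\si(P_0-k)+O(c_1r)$. By (\ref{wbound}), the product of this operator with
the resolvent at $P_0$ is $O(c_1/c_0)$. So (\ref{fiber}) holds if $c_1/c_0$ is small.

Let $X=H_\si(P-\Ps)+\Hs-E_\si(P)$. In the joint spectral representation of $(\Ps,\Hs)$,
(\ref{fiber}) and (\ref{wbound}) give
\[
\|(\Hs+\la)(X+\la)^{-1}\|\le C,\qquad
\|(\Hs+\la)^{1/2}w_\si(P-\Ps)(X+\la)^{-1}\|\le C(1+\la^{-1})^{1/2}.
\]
By (\ref{split2}) and (\ref{Abound}), for $\la\ge\si$,
\[
\|(H_{\si'}(P)-\cE(P)-X)(X+\la)^{-1}\|\le C(\si+\si/\la)^{1/2},
\]
and (\ref{step1}) follows. For real $P$ we have $X\ge(1-|P|)\Hs$ by Lemma \ref{lip}.
Enlarging $C_2$, we get from (\ref{split2}), (\ref{Abound}) and (\ref{wbound}) the form
bound
\begin{equation}\label{form}
H_{\si'}(P)-\cE(P)+\la_0\ge\tfrac12(X+\si)\ge c(\Hs+\si).
\end{equation}

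\emph{Step 2.} With $r_1=c_2r/|\ln\kappa|$ and $c_2$ small,
\begin{equation}\label{step2}
\|(H^0(P)+\la)^{-1}\|\le C/\la\qquad\hbox{for }\la>0,\ P\in B(P_0,r_1).
\end{equation}
The analytic function $P\mapsto e^{-tK(v)}$ is bounded by $\kappa^{-C}$ on $B(P_0,c_1r)$,
by Lemma \ref{semigroup}, and by $1$ at real points. By Lemma \ref{twoconst} it is bounded
by $2$ on $B(P_0,r_1)$. Integrating in $t$ gives (\ref{step2}) on the range of $\Pi(P)$.
On the range of $1-\Pi(P)$ we may replace $L$ by $L+\si\Pi$. By (R2) and the spectral
theorem for $K(v_0)$,
\[
\|(K(v_0)+\si+\la)(L+\si\Pi+K(v_0)+\la)^{-1}\|\le C .
\]
Since $\|(K(v)-K(v_0))(K(v_0)+\si)^{-1}\|\le C|v-v_0|\le Cc_2$, a Neumann series
completes this step.

\emph{Step 3.} Let $T=(H_{\si'}(P)-\cE(P)+\la_0)^{-1}$ and $T^0=(H^0(P)+\la_0)^{-1}$. For
\emph{real} $P\in B(P_0,r_1)$,
\begin{equation}\label{step3}
\|T-T^0\|\le C\kappa^{1/8}/\si .
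\end{equation}
Let $M=\kappa^{-1/4}$ and $Q=1_{\{K(v)\le M\si\}}$. This projection commutes with $L$ and
$T^0$. By (\ref{form}), both $T(1-Q)$ and $T^0(1-Q)$ have norm at most $CM^{-1/2}/\si$. By
(\ref{vanhove}), $\|(N+1)^jQ\|\le C_j(M/\theta)^j$. Since $\si M/\theta\le1$,
(\ref{zbound}) gives
\begin{equation}\label{zQ}
\|(1+\Hs)^{1/2}zQ\|\le C\si M/\theta,\qquad\|z^2Q\|\le C(\si M/\theta)^2 .
\end{equation}
Next, $\nabla_P(L+\si)^{-1}=-(L+\si)^{-1}u(L+\si)^{-1}$. By (\ref{res}) and Cauchy's
estimate, this operator has norm at most $C/(\si r)$. Also
$\|u(L+\si)^{-1}\|\le C/\si$. By the Schwarz inequality,
\begin{equation}\label{usmall}
\|(L+\si)^{-1/2}u(L+\si)^{-1}\|\le C\si^{-1}r^{-1/2}.
\end{equation}
The identity $H_\si(P)=2H_\si(P-k)-H_\si(P-2k)+k^2$ and Lemma \ref{lip} give
$L\le2X+\Hs^2$, in each fiber of $(\Ps,\Hs)$. With (\ref{form}) we obtain
\begin{equation}\label{LT}
\|(L+\si)^{1/2}(1+\Hs)^{-1/2}T\|\le C\si^{-1/2}.
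\end{equation}
The range of $T^0Q$ lies in $\D$, so $(T^0-T)Q=T(u\cdot z+\frac12z^2)T^0Q$ by
(\ref{diff}). Using (\ref{zQ}), (\ref{usmall}), (\ref{LT}) and $\|(L+\si)T^0\|\le1$, we
find
\[
\si\|T-T^0\|\le C\big(M^{-1/2}+\kappa^{1/2}M/\theta+\si(M/\theta)^2\big)\le C\kappa^{1/8}.
\]

\emph{Step 4.} By Steps 1 and 2, $T-T^0$ is analytic and bounded by $C/\si$ on
$B(P_0,r_1)$. By (\ref{step3}) and Lemma \ref{twoconst},
$\|T-T^0\|\le C\kappa^{1/16}/\si$ on $B(P_0,r_1/4)$. For $\si'\le\la\le\la_0$,
(\ref{step2}) gives
\[
\|(1-(\la_0-\la)T^0)^{-1}\|=\|1+(\la_0-\la)(H^0+\la)^{-1}\|\le C\si/\la\le C/\theta .
\]
Since $\kappa^{1/16}/\theta$ is small, the bound $C\si/\la$ also holds with $T$ in place
of $T^0$. Multiplying by $T$, we see that (\ref{step1}) holds on $B(P_0,r_1/4)$ for all
$\la\ge\si'$.

Finally, the lowest eigenvalue $0$ of $H^0(P_0)$ is simple, with a gap at least
$\min(\delta\si,(1-p_0)\si')\ge2\delta\si'$. By (\ref{step3}) and the min-max principle
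for $T$ and $T^0$, we get (\ref{roughE}), and a gap at least
$2\delta\si'-C\kappa^{1/8}\si\ge\delta\si'$ above a simple eigenvalue of
$H_{\si'}(P_0)$. We conclude by Lemma \ref{criterion}.
\end{proof}

\subsection{Uniform estimates}

We denote by $R_\si(P)=(L+\si\Pi)^{-1}(1-\Pi)$ the reduced resolvent of $H_\si(P)$ at
$E_\si(P)$.

\begin{prop}\label{shell}
For every $e\in\R$ there is $p_*(e)\in(0,1]$, with $p_*(e)\to1$ as $e\to0$, such that the
following holds for small $\si$, uniformly on each ball $\{|P|\le p\}\subset\R^3$ with
$p<p_*$.
\begin{enumerate}
\item[(i)] $H_\si(P)$ has a simple ground state $\Psi_\si(P)$, real, normalized and smooth
in $P$. For all $\alpha$,
\[
\|\partial^\alpha\Psi_\si\|_\D=O(\si^{0-}),\qquad
\|\partial^\alpha R_\si\|_{\mathcal B(\F_\si,\D)}=O(\si^{-1-}).
\]
\item[(ii)] $E$ is smooth, $|\nabla E(P)|\le|P|$, and
$\partial^\alpha(E_\si-E)=O(\si^{1-})$ for all $\alpha$.
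\item[(iii)] Let $0<\mu\le\si/2$ and $v=\nabla E(P)$, and let $g_v,\Es$ refer to the shell
$[\mu,\si)$. Then, uniformly in $\mu$ and with a sign independent of $P$,
\[
E_\mu=E_\si+\Es(v)+O(\si^{2-}),\qquad
\Psi_\mu=\pm\Psi_\si\otimes W(g_v)\Omega+O(\si^{1-}).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Take $\kappa_*$ as in Lemma \ref{step}, smaller if necessary, and apply Proposition
\ref{start}. It suffices to prove the statements inside the balls obtained there. Define
\[
\kappa_j=\si_j/r_j,\qquad\si_{j+1}=2\kappa_j^{1/40}\si_j,\qquad
r_{j+1}=cr_j/|\ln\kappa_j| .
\]
Then $\kappa_{j+1}\le\kappa_j^{51/50}$. By induction, $(P_0,\si,r_{j+1})$ satisfies $(R)$
for all $\si\in[\si_{j+1}/2,\si_j/2]$. Moreover $\ln(r_j/r_{j+1})$ is both
$o(\ln(\si_j/\si_{j+1}))$ and $O(\ln|\ln\si_j|)$, so $|\ln r_{j+1}|=o(|\ln\si_j|)$.
Hence, for every $\eta>0$ and all small $\si$,
\begin{equation}\label{allscales}
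(P_0,\si,\si^\eta)\ \hbox{ satisfies }(R).
\end{equation}
On $B(P_0,\si^\eta)$ the functions $E_\si$, $\Pi$ and $\si R_\si$ are analytic and
bounded. The last two are also bounded in $\mathcal B(\F_\si,\D)$, because $L\Pi=0$ and
$LR_\si=1-\Pi$. By Cauchy's estimates all their derivatives at $P_0$ are $O(\si^{0-})$.
A real line bundle over a ball is trivial, so $\Psi_\si$ exists and is unique up to one
sign. Near $P_0$ it equals $\Pi(P)\Psi_\si(P_0)/\|\Pi(P)\Psi_\si(P_0)\|$. This proves
$(i)$.

Now let $\si/4\le\si'\le\si/2$. By (\ref{roughE}), $E_{\si'}-E_\si=O(\si)$, and by
interpolation its derivatives are $O(\si^{1-})$. Summing over dyadic scales and using
Lemma \ref{lip} gives $(ii)$.

For $(iii)$ consider first the shell $[\si',\si)$, with $v=\nabla E_\si$. Let
$\Xi=W(g_v)\Omega$ and $Y=\Psi_\si\otimes\Xi+\sum_i\partial_i\Psi_\si\otimes z_i\Xi$. We
have $K(v)\Xi=0$ and $L\nabla\Psi_\si+u\Psi_\si=0$. Hence, by (\ref{diff}),
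(\ref{zbound}) and $(i)$,
\[
(H_{\si'}-E_\si-\Es(v))Y
=(K(v)+u\cdot z)\sum_i\partial_i\Psi_\si\otimes z_i\Xi+\tfrac12z^2Y=O(\si^{2-}).
\]
By (\ref{roughE}) and (\ref{allscales}), $E_\si+\Es(v)$ is at distance at least $c\si$
from the spectrum of $H_{\si'}$ on $\Psi_{\si'}^\perp$. Therefore
$E_{\si'}=E_\si+\Es(v)+O(\si^{2-})$ and $\Psi_{\si'}=\pm\Psi_\si\otimes\Xi+O(\si^{1-})$.
The sign is constant by continuity. By $(ii)$, replacing $\nabla E_\si$ by $\nabla E$
does not change these errors. Any $\mu\le\si/2$ is reached from $\si$ by steps with
ratios in $[1/4,1/2]$, and the errors form a geometric series.
\end{proof}

\section{Proof of Theorem \ref{main state}}\label{sec state}

From now on $\si=\eps^{4/5}$, and the shell of subsection \ref{sub shell} is $[\mu,\si)$.
We call \emph{soft} the photons in this shell and \emph{hard} those above it. Functions of
$P$ are regarded as functions on phase space through $P=p-\Aex(q)$. We choose the sign of
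$\Psi_\si$ so that the sign in Proposition \ref{shell}$(iii)$ is $+$. The rules for the
Weyl product $\#$ are recalled in Appendix B.

\subsection{Hard photons}\label{sub hard}

Since $p-\Aex(q)$ is affine in $p$ with constant coefficient, $H^\eps$ is exactly the Weyl
quantization of $H(P)+V$. Let $\mathsf H=H_\si(P)+V$. The compact set
$\cK'=\bigcup_{0\le\tau\le\tau_0}{\rm supp}\,\chi_\tau$ lies in $\{|P|<p_1\}$.

\begin{Lemma}\label{hard}
There are a $\D\cap\F_\si$-valued symbol $\Theta\in S^0$, supported in a fixed compact
set, and a complex symbol $\tilde h\in h+S^{4/5}$, such that near $\cK'$
\begin{equation}\label{inter}
\mathsf H\#\Theta-\Theta\#\tilde h\in S^3,\qquad\Theta-\Psi_\si\in S^{1/5},\qquad
\ell:=\tilde h-h+\Es(v)\in S^{6/5}.
\end{equation}
Moreover $\Theta=\Psi_\si$ near ${\rm supp}\,\chi$.
\end{Lemma}

\begin{proof}
We work on $\{|P|<p_1\}$. Let $\Theta_0=\Psi_\si$, $h_0=E_\si+V$ and $L=\mathsf H-h_0$.
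Write $(a\#b)_i$ for the coefficient of $\eps^i$ in the expansion of the Weyl product.
For $j\ge1$ define recursively
\[
Y_j=\sum_{\substack{i+l+l'=j\\ l,l'<j}}(\Theta_l\#h_{l'})_i
-\sum_{i=1}^j(\mathsf H\#\Theta_{j-i})_i,\qquad
h_j=-(\Psi_\si,Y_j),\qquad\Theta_j=R_\si Y_j .
\]
Then $L\Theta_j=h_j\Psi_\si+Y_j$. This is the equation of order $j$ in
$\mathsf H\#\sum\eps^j\Theta_j=\sum\eps^j\Theta_j\#\sum\eps^jh_j$. By Proposition
\ref{shell} and induction, $Y_j$ and $h_j$ are $O(\si^{1-j-})$, and $\Theta_j$ is
$O(\si^{-j-})$ in $\D$, together with all derivatives.

We claim that $h_1=0$. We have
$Y_1=\frac\ic2(2\{h_0,\Psi_\si\}+\{L,\Psi_\si\})$. Since $\Psi_\si$ is real and
normalized, $(\Psi_\si,\partial\Psi_\si)=0$. Since
$(\partial L)\Psi_\si=-L\partial\Psi_\si$ and $L$ is real,
\[
(\Psi_\si,\{L,\Psi_\si\})=(L\partial_q\Psi_\si,\partial_p\Psi_\si)
-(L\partial_p\Psi_\si,\partial_q\Psi_\si)=0 .
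\]

Let $\Theta=\sum_{j\le15}\eps^j\Theta_j$ and $\tilde h=\sum_{j\le15}\eps^jh_j$. As
$\eps/\si=\eps^{1/5}$, the first two statements of (\ref{inter}) hold, and
$\tilde h-h_0\in S^{6/5}$. By Proposition \ref{shell} and interpolation,
$h_0-h+\Es(v)\in S^{8/5}$. Near ${\rm supp}\,\chi$ nothing depends on $q$, so $\Theta_j$
and $h_j$ vanish there for $j\ge1$. Finally we multiply $\Theta$ and $\tilde h-h$ by a
function in $C_0^\infty(\{|P|<p_1\})$ equal to $1$ near $\cK'$.
\end{proof}

\subsection{Soft photons}\label{sub soft}

For $\xi$ near ${\rm supp}\,\chi$ let $v(\tau)=v(\Phi_\tau\xi)$. Let
$\tilde\Xi_\tau(\xi)$ be the solution of
\begin{equation}\label{transport}
\ic\eps\partial_\tau\tilde\Xi_\tau=K(v(\tau))\tilde\Xi_\tau,\qquad
\tilde\Xi_0=W(g_{v(0)})\Omega,
\end{equation}
and set $\Xi_\tau=\tilde\Xi_\tau\circ\Phi_{-\tau}$. The solution is explicit. Let
\[
D=1-n\cdot v,\qquad b=P_\perp v/D,
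\]
so that $g_v=-eG\om^{-1}b$ on the shell. Then
$\tilde\Xi_\tau=e^{\ic\vartheta(\tau)}W(g_{v(\tau)}+f_\tau)\Omega$, where, on the shell,
\begin{equation}\label{field}
f_\tau(k)=\frac{eG}{\om}\int_0^\tau
\exp\Big(-\frac{\ic\om}{\eps}\int_s^\tau D\,\dd s'\Big)\,\dot b(s)\,\dd s,\qquad
\vartheta(\tau)=-\frac e\eps\int_0^\tau\Re\!\int G\,v(s)\cdot f_s\,\dd k\,\dd s .
\end{equation}
Indeed $g=g_v+f$ solves $\ic\eps\dot g=\om_vg+eGP_\perp v$, which is Maxwell's equation
in the frame centered at the charge. The part $f_\tau$ is the radiated field.

\begin{Lemma}\label{soft}
(i) $(N+1)^j\chi_\tau\Xi_\tau\in S^0$ for all $j$.

(ii) With $\Delta(\tau,\xi)=\int_0^\tau\Frad(\Phi_s\xi)\dd s$, we have
\[
(\tilde\Xi_\tau,z\tilde\Xi_\tau)-\nabla\Es(v(\tau))-\eps\Delta(\tau,\cdot)\in S^{6/5}.
\]
\end{Lemma}

\begin{proof}
By hypothesis $(I)(i)$, $v(s)$ is constant for small $s$. We extend it as a constant to
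$s<0$. In (\ref{field}) take $t=\int_s^\tau D\,\dd s'$ as the variable of integration, and
let $\beta(t)=\dot b(s)/D(s)$. The function $\beta$ is real, smooth in $(t,n,\tau,\xi)$
for $t\ge0$, and vanishes for $t\ge2\tau_0$. We get
\[
f_\tau(k)=\frac{eG}\om\,\hat\beta(\om/\eps),\qquad
\hat\beta(\nu)=\int_0^\infty e^{-\ic\nu t}\beta(t)\dd t .
\]
Two integrations by parts give, also for all derivatives in $\xi$,
\begin{equation}\label{beta}
|\hat\beta(\nu)|\le C(1+\nu)^{-1},\qquad|\Re\hat\beta(\nu)|\le C(1+\nu)^{-2}.
\end{equation}
Note that $G^2\om^{-1}\dd k=(2\pi)^{-2}\rho^2\dd\om\,\dd n$. Hence $\vartheta$ is bounded
with its derivatives, and the derivatives of $g=g_v+f_\tau$ have norm
$O(|\ln\eps|^{1/2})$. A derivative of $W(g)\Omega=e^{-\|g\|^2/2}e^{a^*(g)}\Omega$ is a
polynomial in the $a^*(\partial^\alpha g)$ and the
$(\partial^\alpha g,\partial^{\alpha'}g)$, applied to $W(g)\Omega$. This proves $(i)$.

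The expectation of $z$ in $W(g)\Omega$ is $2e\,\Re\int Gg\,\dd k-\int k|g|^2\dd k$. For
$g=g_v$ it equals $\nabla\Es(v)$, by the Feynman-Hellmann formula. Therefore
\[
(\tilde\Xi_\tau,z\tilde\Xi_\tau)-\nabla\Es(v)
=\frac{\eps e^2}{4\pi^2}\int_{\mathbb S^2}\dd n\int_{\mu/\eps}^{\si/\eps}\rho(\eps\nu)^2
\Big(2\,\Re\hat\beta+2n\,(b\cdot\Re\hat\beta)-n|\hat\beta|^2\Big)\dd\nu .
\]
By (\ref{beta}), replacing $\rho$ by $1$ and the interval by $(0,\infty)$ changes the
inner integral by $O(\si^2+\eps/\si+\mu/\eps)=O(\eps^{1/5})$, with all derivatives.
Fourier inversion and Plancherel's formula give
\[
\int_0^\infty2\,\Re\hat\beta\,\dd\nu=\pi\beta(0)=\pi\frac{\dot b(\tau)}{D(\tau)},\qquad
\int_0^\infty|\hat\beta|^2\dd\nu=\pi\int_0^\infty|\beta|^2\dd t
=\pi\int_0^\tau\frac{|\dot b|^2}D\dd s .
\]
Let $\langle\cdot\rangle$ be the average over $n$. By Lemma \ref{angular}, the coefficient
of $\eps$ is
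\[
e^2\Big\langle\frac{\dot b+n(b\cdot\dot b)}D\Big\rangle
-e^2\int_0^\tau\Big\langle\frac{n|\dot b|^2}D\Big\rangle\dd s
=\frac{2e^2}3\Big(\gamma^2\dot v+\gamma^4(v\cdot\dot v)v
-\int_0^\tau\big(\gamma^4\dot v^2+\gamma^6(v\cdot\dot v)^2\big)v\,\dd s\Big).
\]
This vanishes at $\tau=0$. Using $\dot\gamma=\gamma^3v\cdot\dot v$, one finds that its
derivative is (\ref{frad}).
\end{proof}

\begin{rmk}
In the last formula the terms outside the integral form the Schott momentum, and the
integral is the radiated momentum given by the Larmor-Li\'enard formula.
\end{rmk}

\subsection{The approximate solution}

\begin{prop}\label{approx}
There are symbols $j_\tau\in S^0$, such that $J_\tau=\Op(j_\tau)$ maps $L^2(\R^3)$ into
$D(H^\eps)$ and
\begin{enumerate}
\item[(i)] $j_\tau-\chi_\tau\Psi_\si\otimes\Xi_\tau\in S^{1/5}$ and
$j_0-\chi\Psi_\mu\in S^{4/5}$,
\item[(ii)] $\ic\eps\partial_\tau J_\tau-H^\eps J_\tau+J_\tau\Op(h)=\Op(y_\tau)$ with
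$y_\tau\in S^{8/5}$.
\end{enumerate}
\end{prop}

\begin{proof}
Define
\[
X_\tau=\chi_\tau\exp\Big(-\frac\ic\eps\int_0^\tau\ell\circ\Phi_{s-\tau}\,\dd s\Big)\Xi_\tau,
\qquad\Theta^z=\Theta+z\cdot\partial_p\Theta,\qquad
h^z=\tilde h+z\cdot\partial_p\tilde h+\Hs,
\]
and $j_\tau=\Theta^z\#X_\tau$, the photons below $\mu$ being in the vacuum. The
exponential belongs to $1+S^{1/5}$. By Lemma \ref{soft}$(i)$ and (\ref{zbound}), each
factor $z$ or $\Hs$ acting on $X_\tau$ gains $\si=\eps^{4/5}$. Now $(i)$ follows from Lemma
\ref{hard}, from Proposition \ref{shell}$(iii)$ and from interpolation; here we use that
$\mu$ is a power of $\eps$. The range of $J_\tau$ lies in the Sobolev space
$H^2(\R^3;\D)$, which is contained in $D(H^\eps)$.

The coupling to the photons below $\mu$, acting on their vacuum, contributes a symbol of
size $\mu\le\eps^2$. So in $(ii)$ we can replace the symbol of $H^\eps$ by
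\[
\mathsf H^z=\mathsf H+z\cdot\partial_p\mathsf H+\tfrac12z^2+\Hs,
\]
see (\ref{split1}). With $Z=\mathsf H\#\Theta-\Theta\#\tilde h$, we have the identity
\[
\mathsf H^z\#\Theta^z-\Theta^z\#h^z=Z+z\cdot\partial_pZ+\tfrac12z^2\Theta^z
+[\Hs,z]\cdot\partial_p\Theta
+\sum_{i,l}z_iz_l\big(\partial_{p_i}\mathsf H\#\partial_{p_l}\Theta
-\partial_{p_i}\Theta\#\partial_{p_l}\tilde h\big).
\]
Near the support of $X_\tau$, $Z$ belongs to $S^3$. Each of the last three terms contains
at least two factors $z$ or $\Hs$. Hence the Weyl product of the right side with $X_\tau$
is in $S^{8/5}$. It remains to show that
\begin{equation}\label{remains}
(N+1)\big(\ic\eps\partial_\tau X_\tau-h^z\#X_\tau+X_\tau\#h\big)\in S^{8/5}.
\end{equation}
Near $\cK'$ we have $h^z-h=K(v)+\ell+z\cdot\partial_p(\tilde h-h)$. Thus, modulo
$S^{8/5}$ and with any power of $N+1$ as a weight,
\[
h^z\#X_\tau-X_\tau\#h=-\ic\eps\{h,X_\tau\}+(K(v)+\ell)X_\tau .
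\]
By (\ref{transport}),
$\ic\eps(\partial_\tau X_\tau+\{h,X_\tau\})=(K(v)+\ell)X_\tau$, and (\ref{remains})
follows.
\end{proof}

\begin{proof}[\textbf{\upshape Proof of Theorem \ref{main state}}]
Let $\chi^0\in C_0^\infty(\{|p|<p_1\})$ be real and equal to $1$ near the momenta of
${\rm supp}\,\chi$. Set
\[
u_\tau=e^{-\ic\tau\Op(h)/\eps},\qquad
U_\tau=e^{-\ic\tau H^\eps/\eps}\,\Op\big(\chi^0(p)\Psi_\mu(p)\big)\Op(\chi),\qquad
\tilde U_\tau=J_\tau u_\tau .
\]
By hypothesis $(I)(iii)$,
\begin{equation}\label{initial}
\psi(\tau)=U_\tau\varphi+O(\eps^\infty),\qquad
U_\tau^*U_\tau\varphi=U_0^*U_0\varphi=\varphi+O(\eps^\infty).
\end{equation}
By Proposition \ref{approx}, $U_0-\tilde U_0\in\Op(S^{4/5})$ and
$(\ic\eps\partial_\tau-H^\eps)\tilde U_\tau=\Op(y_\tau)u_\tau$. Duhamel's formula gives
\begin{equation}\label{duhamel}
U_\tau-\tilde U_\tau=O(\eps^{3/5-}).
\end{equation}
The theorem follows from Proposition \ref{approx}$(i)$, with the error $O(\eps^{1/5-})$.
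\end{proof}

\section{Proof of Theorem \ref{main LL}}\label{sec LL}

The error (\ref{duhamel}) is larger than the effect that we want to compute. We first use
unitarity to show that it enters expectation values only through its square. Fix $\tau$
and let $B=u_\tau^*\zeta u_\tau$. We write $\simeq$ for equality up to
$O(\eps^{6/5-})$ in operator norm.

\begin{Lemma}\label{square}
$U_\tau^*\zeta U_\tau\simeq U_0^*U_0B+u_\tau^*J_\tau^*[\zeta,J_\tau]u_\tau$.
\end{Lemma}

\begin{proof}
Let $Y_s=U_s-\tilde U_s$ and $C_s=Y_s^*\tilde U_s$. We have
$C_s=U_s^*\tilde U_s-\tilde U_s^*\tilde U_s$. Differentiating both terms gives
\[
\partial_sC_s=-\frac\ic\eps Y_s^*\Op(y_s)u_s-\frac\ic\eps u_s^*\Op(y_s)^*J_su_s .
\]
The first term is $O(\eps^{6/5-})$ by (\ref{duhamel}). The second is
$u_s^*\Op(c_s)u_s$ with a \emph{scalar} symbol $c_s\in S^{3/5}$. By Egorov's theorem,
$u_sBu_s^*=\Op(\zeta\circ\Phi_{\tau-s})+O(\eps^2)$. So the commutator of the second term
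with $B$ is $O(\eps^{8/5-})$. In the same way $[C_0,B]=O(\eps^{9/5-})$, because $C_0$ has a
scalar symbol in $S^{4/5}$. Hence $[C_\tau,B]\simeq0$.

Next, $\zeta\tilde U_\tau=\tilde U_\tau B+[\zeta,J_\tau]u_\tau$, and the last term is
$O(\eps^{1-})$. Inserting $U_\tau=\tilde U_\tau+Y_\tau$ we obtain
\begin{align*}
U_\tau^*\zeta U_\tau&\simeq\tilde U_\tau^*\tilde U_\tau B+C_\tau B+BC_\tau^*
+\tilde U_\tau^*[\zeta,J_\tau]u_\tau,\\
U_0^*U_0=U_\tau^*U_\tau&\simeq\tilde U_\tau^*\tilde U_\tau+C_\tau+C_\tau^* .
\end{align*}
Since $BC_\tau^*\simeq C_\tau^*B$, the lemma is proved.
\end{proof}

\begin{Lemma}\label{berry}
$u_\tau^*J_\tau^*[\zeta,J_\tau]u_\tau\simeq\Op(d_\tau)$, where $d_\tau\in S^1$ and, near
$\cK$,
\[
d_\tau-\eps\int_0^\tau\Delta(s,\cdot)\cdot\{v\circ\Phi_s,\zeta\circ\Phi_\tau\}\,\dd s
\in S^{6/5}.
\]
\end{Lemma}

\begin{proof}
The symbol of $J_\tau^*[\zeta,J_\tau]$ is $\ic\eps(j_\tau,\{j_\tau,\zeta\})$ modulo $S^2$.
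By Proposition \ref{approx}$(i)$ we can replace $j_\tau$ by
$\chi_\tau\Psi_\si\otimes\Xi_\tau$, modulo $S^{6/5}$. By Egorov's theorem we can take for
$d_\tau$ the resulting symbol composed with $\Phi_\tau$. Now $\chi=1$ near $\cK$,
$(\Psi_\si,\partial\Psi_\si)=0$, and $\Phi_\tau$ is symplectic. So, near $\cK$,
\[
d_\tau=\ic\eps\big(\tilde\Xi_\tau,\{\tilde\Xi_\tau,\zeta\circ\Phi_\tau\}\big).
\]
Let $\partial$ be a derivative with respect to $\xi$. Differentiating (\ref{transport}),
with $\partial K=(z-\nabla\Es(v))\cdot\partial v$, gives
\[
\partial_s\,\ic\eps(\tilde\Xi_s,\partial\tilde\Xi_s)
=\big((\tilde\Xi_s,z\tilde\Xi_s)-\nabla\Es(v(s))\big)\cdot\partial(v\circ\Phi_s).
\]
Moreover $(\tilde\Xi_0,\partial\tilde\Xi_0)=0$, since $\tilde\Xi_0$ is real and
normalized. We integrate in $s$ and apply Lemma \ref{soft}$(ii)$.
\end{proof}

\begin{Lemma}\label{classical}
Near ${\rm supp}\,\chi$ one has, with all derivatives,
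\[
\zeta\circ q^\eps_\tau=\zeta\circ\Phi_\tau
+\eps\int_0^\tau\Delta(s,\cdot)\cdot\{v\circ\Phi_s,\zeta\circ\Phi_\tau\}\,\dd s+O(\eps^2).
\]
\end{Lemma}

\begin{proof}
The left side is smooth in $(\eps,\xi)$, so it suffices to compute its derivative at
$\eps=0$ for fixed $\xi$. Let $\xi(s)=(q(s),p(s))$ be the trajectory, starting at $\xi$,
of the time-dependent Hamiltonian
\[
E\big(p-\Aex(q)+\eps\Delta(s,\xi)\big)+V(q)=h+\eps\Delta(s,\xi)\cdot v+O(\eps^2).
\]
Then $q(s)$ and $P(s)=p(s)-\Aex(q(s))+\eps\Delta(s,\xi)$ solve (\ref{LL}), with the same
initial data and with $\Frad$ evaluated at $\Phi_s\xi$. Hence
$q(\tau)=q^\eps_\tau(\xi)+O(\eps^2)$. On the other hand,
\[
\frac{\dd}{\dd s}\,\zeta\circ\Phi_{\tau-s}(\xi(s))
=\eps\Delta(s,\xi)\cdot\{v,\zeta\circ\Phi_{\tau-s}\}(\Phi_s\xi)+O(\eps^2).
\]
We integrate over $[0,\tau]$ and use that $\Phi_s$ is symplectic.
\end{proof}

\begin{proof}[\textbf{\upshape Proof of Theorem \ref{main LL}}]
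By (\ref{initial}), Lemmas \ref{square} and \ref{berry} and Egorov's theorem,
\[
(\psi(\tau),\zeta\psi(\tau))
=\big(\varphi,\Op(\zeta\circ\Phi_\tau+d_\tau)\varphi\big)+O(\eps^{6/5-}).
\]
By Lemmas \ref{berry} and \ref{classical}, this symbol agrees with
$\chi\,\zeta\circ q^\eps_\tau$ near $\cK$, modulo $S^{6/5}$. By hypothesis $(I)(iii)$, a
symbol in $S^0$ which vanishes near $\cK$ contributes $O(\eps^\infty)$. Since
$6/5>7/6$, the theorem is proved.
\end{proof}

\appendix
\section{Appendix A}

We compute the classical angular averages used in Lemma \ref{soft}. Recall that
$D=1-n\cdot v$ and $b=P_\perp v/D$.

\begin{Lemma}\label{angular}
For a real curve $v(\tau)$ with $|v|<1$,
\[
\Big\langle\frac{\dot b+n(b\cdot\dot b)}D\Big\rangle
=\frac23\big(\gamma^2\dot v+\gamma^4(v\cdot\dot v)v\big),\qquad
\Big\langle\frac{n|\dot b|^2}D\Big\rangle
=\frac23\big(\gamma^4\dot v^2+\gamma^6(v\cdot\dot v)^2\big)v .
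\]
\end{Lemma}

\begin{proof}
For $c\in\R^3$ let $b_c=(c\cdot\nabla_v)b=(P_\perp c+(n\cdot c)b)/D$. Then
$\dot b=b_{\dot v}$ and
\[
|b_c|^2=\frac{c^2}{D^2}+\frac{2(n\cdot c)(v\cdot c)}{D^3}
-\frac{(n\cdot c)^2}{\gamma^2D^4}.
\]
We have $\langle D^{-2}\rangle=\gamma^2$. Differentiating in $v$ gives
\begin{gather*}
\langle nD^{-3}\rangle=\gamma^4v,\qquad
\langle n(n\cdot c)D^{-4}\rangle=\tfrac13\big(\gamma^4c+4\gamma^6(v\cdot c)v\big),\\
\langle n(n\cdot c)^2D^{-5}\rangle
=\tfrac13\gamma^6c^2v+2\gamma^8(v\cdot c)^2v+\tfrac23\gamma^6(v\cdot c)c .
\end{gather*}
These three formulas give the second identity. We also obtain
$\langle|b_c|^2\rangle=\frac23(\gamma^2c^2+\gamma^4(v\cdot c)^2)$. Since
$c\cdot(\dot b+n(b\cdot\dot b))/D=b_c\cdot b_{\dot v}$, the first identity follows by
polarization.
\end{proof}

\section{Appendix B}

\begin{Lemma}[two constants theorem]\label{twoconst}
Let $P_0$ be real and let $F$ be analytic on $B(P_0,r)$, with values in a Banach space.
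Suppose that $\|F\|\le M$, and that $\|F\|\le M'\le M$ at real points. Then, for
$P\in B(P_0,r/4)$,
\[
\|F(P)\|\le M'(M/M')^{2|\Im P|/r}\le(MM')^{1/2}.
\]
\end{Lemma}

\begin{proof}
The function $t\mapsto\ln\|F(\Re P+t\,\Im P/|\Im P|)\|$ is subharmonic on the half disc
$|t|<3r/4$, $\Im t>0$. Seen from $t=\ic s$, the half circle has harmonic measure
$\frac4\pi\arctan\frac{4s}{3r}\le2s/r$.
\end{proof}

We set $\{a,b\}=\partial_pa\cdot\partial_qb-\partial_qa\cdot\partial_pb$. For the next
theorem see \cite[Appendix A]{teufel} and \cite[Chapter IV]{robert}.

\begin{teo}[Weyl calculus]
Consider symbols on $\R^6$ whose values are bounded operators between Hilbert spaces, and
which are bounded with all their derivatives. The bounds below depend only on finitely
many derivatives, and linearly on each of $a$ and $b$.
\begin{enumerate}
\item[(i)] $\Op(a)$ is bounded uniformly in $\eps\le1$, and $\Op(a)^*=\Op(a^*)$.
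\item[(ii)] $\Op(a)\Op(b)=\Op(a\#b)$, where
$a\#b=\sum_{i<j}\eps^i(a\#b)_i+O(\eps^j)$ with all derivatives, for every $j$. Here
$(a\#b)_i$ is bilinear in the derivatives of order $i$ of $a$ and $b$, $(a\#b)_0=ab$ and
$(a\#b)_1=\frac1{2\ic}\{a,b\}$. If $a$ is scalar, then
$a\#b-b\#a=-\ic\eps\{a,b\}+O(\eps^3)$. The same holds if $a$ and its derivatives grow at
most like a fixed power of $p$, while $b$ is rapidly decreasing.
\item[(iii)] (Egorov) If $h$ is real and $a$ is scalar, then, locally uniformly in $\tau$,
\[
e^{\ic\tau\Op(h)/\eps}\Op(a)e^{-\ic\tau\Op(h)/\eps}=\Op(a\circ\Phi_\tau)+O(\eps^2).
\]
\end{enumerate}
\end{teo}

\end{document}
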